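\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\numberwithin{equation}{section}
\newenvironment{pf}{\par\noindent{\sc Proof.}\ }{\qed\par\medskip}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\IA}{\mathbb A}
\newcommand{\IC}{\mathbb C}
\newcommand{\IF}{\mathbb F}
\newcommand{\IO}{\mathbb O}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\Mns}{\mathsf{Mns}}
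\newcommand{\ten}{\otimes}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}

\title[Coxeter categories at complex parameters]{Coxeter categories and the Casimir connection at complex values of the deformation parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a symmetrisable Kac--Moody algebra. For a formal parameter $\hbar$, Appel and Toledano Laredo transferred the braided Coxeter structure on integrable, category $\cO$ modules from $U_\hbar\g$ to $\g$. We determine the numerical parameters $q=e^{\pi\sqrt{-1}h}$ for which such a transfer exists: it does precisely when $h\notin\IQ$ or $h\in\IZ$, and it is then given by the KZ and Casimir connections. For every $h\in\IC$, we show that Lusztig's divided power algebra acts on the horizontal sections of the Casimir connection, and that the monodromy is given by its quantum Weyl group operators. The sections with values in a simple module form a Weyl module if $h\notin\IQ_{<0}$, and a dual Weyl module if $h\notin\IQ_{>0}$. We deduce a Drinfeld--Kohno theorem for the KZ equations of $\g$ at all values of $h$.
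\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $\g$ be a complex symmetrisable Kac--Moody algebra with Dynkin diagram $D$. The quantum Weyl group operators of $U_\hbar\g$, and the $R$--matrices attached to the subdiagrams of $D$, organise its integrable, category $\cO$ modules into a \emph{braided Coxeter category}. The main theorem of Appel and Toledano Laredo in \cite{ATL1} is that this structure is equivalent to one on $\g$--modules, with the usual restriction functors and trivial vertical joins. In \cite{ATL2}, they identify the latter with the structure defined by the KZ and Casimir connections. In particular, the quantum Weyl group describes the monodromy of the Casimir connection, as proved earlier for semisimple $\g$ in \cite{TL1,TL2}.

All these results hold over $\IC[[\hbar]]$. The goal of this paper is to determine what happens at each complex value $\hbar=2\pi\iota h$, where $\iota=\sqrt{-1}$.

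\subsection{}
The following is known for numerical $h$. If $h\notin\IQ$, the KZ associator and the $R$--matrix define equivalent braided monoidal categories of integrable modules. This is due to Kazhdan--Lusztig in finite type \cite{KL}, and follows from Etingof--Kazhdan \cite[Thm.~4.10]{EK} in general. These equivalences do not address restriction to Levi subalgebras or the quantum Weyl group.

That the equivalence of Coxeter categories can be specialised to all $h\notin\IQ$ is conjectured in \cite[\S1.2]{ATL2}. The formal theorem implies a description of the Casimir monodromy for generic $h$, but gives no control on the exceptional values. For $\mathfrak{gl}_n$ and $h\notin\IQ$, Xu constructs representations of the quantum group from Stokes matrices \cite{X}. At roots of unity, Finkelberg and Schechtman propose a conjectural counterpart of the monodromy theorem in terms of factorisable sheaves \cite{FS}.

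\subsection{}\label{ss:A}
Normalise the invariant form by $(\alpha_i,\alpha_j)=d_ia_{ij}$, where the $d_i$ are positive integers with greatest common divisor $1$, and set $q=e^{\pi\iota h}$. For $B\subseteq D$, let $\cO_B$ be the category of integrable, category $\cO$ modules over the Levi subalgebra $\fl_B\subseteq\g$, and $\cO_{q,B}$ its analogue for Lusztig's divided power form $U_q\fl_B$. Let $\IO_q$ be the braided Coxeter category formed by the $\cO_{q,B}$ (see \ref{ss:cox}).

\begin{theorem}\hfill
\begin{enumerate}
\item Assume that $h\notin\IQ$ or $h\in\IZ$. Then, the KZ and Casimir connections with parameter $h$ define a braided Coxeter category $\IO^h_\g$ such that
\begin{itemize}
\item the category attached to $B\ne\emptyset$ is $\cO_B$, with the KZ associator and braiding
\item the restriction functors are the usual ones, with a suitable tensor structure, and the vertical joins are trivial.
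\end{itemize}
Taking horizontal sections of the Casimir connection gives an equivalence of braided Coxeter categories $\IO_\g^h\to\IO_q$. On each weight space, all these data are meromorphic functions of $h\in\IC$, with poles in $\IQ\setminus\IZ$.
\item If $h\in\IQ\setminus\IZ$, then $\cO_D$ and $\cO_{q,D}$ are not equivalent, even as abelian categories.
\end{enumerate}
\end{theorem}

Part (1) provides the equivalence predicted in \cite{ATL2}. We construct it directly, and do not rely on the formal theorem. It also holds for the extended Kac--Moody algebras and categories $\cO_\infty$ of \cite{ATL1} (see \ref{ss:rem}). Its Taylor expansion at $h=0$ is a formal transfer for the KZ associator. The formal results of \cite{ATL1} on other associators and on $\mathsf{PROP}$s are not reproved here.

\subsection{}\label{ss:B}
Although the equivalence of categories fails for $h\in\IQ\setminus\IZ$, the description of the monodromy does not. For $V\in\cO_D$, let $H(V)$ be the space of $V$--valued horizontal sections of the Casimir connection on the fundamental chamber, and $\sigma_i\in GL(H(V))$ the monodromy of the $i$th generator of the braid group (see \ref{ss:mon}). Let $L(\lambda)$ be the simple $\g$--module with dominant integral highest weight $\lambda$, and $W_q(\lambda)$, $W^\vee_q(\lambda)$ the corresponding Weyl and dual Weyl modules.

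\begin{theorem}
Let $h\in\IC$ be arbitrary.
\begin{enumerate}
\item $H(V)$ is naturally an object of $\cO_{q,D}$, on which $\sigma_i$ is equal to Lusztig's quantum Weyl group operator $T_i$.
\item $H(L(\lambda))$ is isomorphic to $W_q(\lambda)$ if $h\notin\IQ_{<0}$, and to $W_q^\vee(\lambda)$ if $h\notin\IQ_{>0}$.
\end{enumerate}
\end{theorem}

The sign of $h$ cannot be ignored. For the adjoint representation of $\mathfrak{sl}_3$ and $h=1/3$, the identity map of the Cartan subalgebra is a horizontal section of weight zero, which is fixed by $\sigma_1,\sigma_2$. For $h=-5/3$, which gives the same $q$, there is no such non--zero section: it would be a singular vector of weight zero in a dual Weyl module. A similar dependence on the sign is known for rational Cherednik algebras \cite{GGOR}.

\subsection{}\label{ss:C}
The same method applies to Artin's braid group $B_n$. A vector is called \emph{singular} if it is killed by all divided powers $E_i^{(r)}$, $r\geq1$.

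\begin{theorem}
Let $h\notin\IQ_{>0}$. The monodromy representation of $B_n$ defined by the KZ equations on $\Hom_\g(L(\nu),L(\lambda)^{\ten n})$ is isomorphic to the $R$--matrix representation on the singular vectors of weight $\nu$ in $W_q^\vee(\lambda)^{\ten n}$.
\end{theorem}

The monodromy representations at $h$ and $-h$ are dual, so this covers all $h\in\IC$. The result is known for $h\notin\IQ$ \cite{V,EK}. In finite type, it follows from the Kazhdan--Lusztig equivalence at the negative levels where the latter is available.

\subsection{}
Our starting point is the twist which Toledano Laredo extracted from the dynamical KZ equations \cite{TL2} (see \cite{ATL2} for Kac--Moody algebras), and the identification of the resulting $R$--matrix with a Stokes matrix by Toledano Laredo and Xu \cite{TLX}. These are formal in $h$. We obtain convergent versions by Cook's method from scattering theory \cite{RS}. As in \cite{X}, the generators of the quantum group are read off a Stokes matrix. We do so in rank one only, and then transport them from the walls of the chamber by the Casimir connection.

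Two further arguments handle roots of unity. First, a pole of $E_i^{(r)}$ would force one of $F_i^{(r)}$, and the two together a pole of the Stokes matrix, which is entire. Second, a singular vector of minimal depth $\beta\neq0$ in $H(L(\lambda))$ must satisfy $(\beta,\beta)<2(\rho,\beta)$, while for $h<0$ an inequality of Fuchs type for the dynamical KZ equation rules this out. This way of playing a Weyl group bound against a Casimir eigenvalue is reminiscent of Sevenhant--Van den Bergh \cite{SV}.

\subsection{Outline of the paper}
Section \ref{s:prelim} collects the algebraic facts we use, and Section \ref{s:ode} the analytic ones. In Section \ref{s:cas}, we construct the tensor structure on horizontal sections, and in Section \ref{s:action} the action of the quantum group. Theorems \ref{ss:B} and \ref{ss:C} are proved in Section \ref{s:weyl}, and Theorem \ref{ss:A} in Section \ref{s:transfer}.

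\section{Kac--Moody algebras and quantum groups}\label{s:prelim}

This section fixes notation, and states the results we need from \cite{K,L,BW}. We write $q^X=\exp(\pi\iota hX)$ and $q_i=q^{d_i}$.

\subsection{Levi subalgebras}\label{ss:km}
Let $\h$ be the Cartan subalgebra of $\g$, which need not be a minimal realisation, $\sQ_+=\sum_i\IZ_{\geq0}\alpha_i$, and fix $\rho\in\h^*$ with $\rho(\alpha_i^\vee)=1$. For $B\subseteq D$, let $\fl_B$ be generated by $\h$ and $\{e_i,f_i\}_{i\in B}$, and let $\sR_B\supset\sR_B^+$ be its roots and positive roots. The objects of $\cO_B$ are the integrable $\fl_B$--modules with finite--dimensional weight spaces $V[\nu]$, and weights in finitely many cones $\lambda-\sQ_+$. They are direct sums of simple modules $L_B(\lambda)$ \cite[Thm.~10.7]{K}.

Let $\Omega^0\in\h\ten\h$ be dual to the invariant form, $\{e^k_{\pm\alpha}\}$ dual bases of $\g_{\pm\alpha}$, and set
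\[\Omega^\alpha=\sum_k e_\alpha^k\ten e_{-\alpha}^k\qquad
\Omega^B=\Omega^0+\sum_{\alpha\in\sR_B}\Omega^\alpha\qquad
\K_\alpha=\sum_k e_{-\alpha}^ke_\alpha^k\qquad
\K_B=\sum_{\alpha\in\sR_B^+}\K_\alpha\]
The following hold \cite[Ch.~2]{K}, where $c(\lambda)=\frac12(\lambda,\lambda+2\rho)$.
\begin{itemize}
\item $\K_B$ acts on $L_B(\lambda)[\nu]$ by the integer $c(\lambda)-c(\nu)$.
\item $\Omega^B$ acts on $L_B(\nu)\subseteq L_B(\lambda)\ten L_B(\lambda')$ by $c(\nu)-c(\lambda)-c(\lambda')$. This is $(\lambda,\lambda')$ if $\nu=\lambda+\lambda'$, and lies in $(\lambda,\lambda')-\IZ_{>0}$ otherwise.
\item The sum of the $\K_\alpha$ over the $\alpha\in\sR_B^+$ in a non--zero class modulo the root lattice of $B'\subseteq B$ commutes with $\fl_{B'}$.
\end{itemize}
Let $\varkappa$ be the operator acting on weight $\nu$ by $(\nu,\nu)/2$, and $\wt s_i=\exp(e_i)\exp(-f_i)\exp(e_i)$.

\subsection{Quantum groups}\label{ss:qg}
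Modules over $U_q\fl_B$ are graded by $\h^*$, with $K_i$ acting on weight $\nu$ by $q^{(\alpha_i,\nu)}$. They carry an action of the divided powers $E_i^{(r)},F_i^{(r)}$, $i\in B$, that is of Lusztig's modified form \cite[Ch.~31]{L}. The category $\cO_{q,B}$ consists of the integrable ones which satisfy the finiteness conditions of \ref{ss:km}. As in \cite{ATL1}, the coproduct is
\begin{equation}\label{eq:cop}
\Delta(E_i)=E_i\ten K_i+1\ten E_i\qquad\qquad\Delta(F_i)=F_i\ten1+K_i^{-1}\ten F_i
\end{equation}
When $q$ is an indeterminate, the following hold.
\begin{itemize}
\item[(Q1)] $\cO_{q,B}$ is semisimple, and its simple objects $L_q(\lambda)$ have the same characters as the $L_B(\lambda)$ \cite[6.2.2, 33.1.3]{L}.
\item[(Q2)] The $R$--matrix satisfies $R\Delta=\Delta^{21}R$ and $R=q^{\Omega^0}\sum_{\beta\in\sQ_+}\Theta_\beta$, where $\Theta_\beta$ has weight $(\beta,-\beta)$, $\Theta_0=1$, and (\cite[4.1]{L}, \cite[Ch.~8]{CP})
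\[\Theta_{r\alpha_i}=q_i^{r(r-1)/2}\prod_{m=1}^r(q_i^m-q_i^{-m})\cdot E_i^{(r)}\ten F_i^{(r)}\]
\item[(Q3)] Let $T_i=T''_{i,1}$ act on weight $\nu$ by $\sum(-1)^bq_i^{b-ac}E_i^{(a)}F_i^{(b)}E_i^{(c)}$, summed over $b-a-c=\nu(\alpha_i^\vee)$. The $T_i$ are invertible and satisfy the braid relations. On each weight space, $T_iE_i^{(r)}T_i^{-1}$ equals $F_i^{(r)}$ up to a sign and a power of $q$. If $B=\{i\}$, then $\Delta(q^\varkappa T_i)=R_{21}\cdot q^\varkappa T_i\ten q^\varkappa T_i$ (\cite[5.2, 5.3.4, 39.4]{L}, \cite[\S13.3]{ATL1}).
\end{itemize}

\subsection{Lattices and Weyl modules}\label{ss:lat}
Fix $h_0\in\IC$. Let $\IA$ be the discrete valuation ring of germs of holomorphic functions of $h$ at $h_0$, and $\IF$ its field of fractions. Since $q\in\IF$ is transcendental, \ref{ss:qg} applies over $\IF$. A \emph{lattice} in a module over $\IF$ is a graded $\IA$--form which is stable under the divided powers. Setting $h=h_0$ in a lattice gives an object of $\cO_{q,B}$ for $q=e^{\pi\iota h_0}$.

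Among the lattices in $L_q(\lambda)$ with highest weight space $\IA v_\lambda$, there is a smallest one $W_\IA(\lambda)$, which is generated by $v_\lambda$, and a largest one $W^\vee_\IA(\lambda)$, its dual under the contravariant form. They specialise to $W_q(\lambda)$ and $W_q^\vee(\lambda)$. Since $v_\lambda$ generates $W_q(\lambda)$, it spans the singular vectors of $W_q^\vee(\lambda)$. We shall need two more facts.
\begin{itemize}
\item[(Q4)] A singular vector of weight $\lambda$ in an object of $\cO_{q,B}$ generates a quotient of $W_q(\lambda)$ \cite[Ch.~31]{L}.
\item[(Q5)] The projection $L_q(\lambda)\ten L_q(\lambda')\to L_q(\lambda+\lambda')$, $v_\lambda\ten v_{\lambda'}\mapsto v_{\lambda+\lambda'}$, maps $W^\vee_\IA(\lambda)\ten W^\vee_\IA(\lambda')$ onto $W^\vee_\IA(\lambda+\lambda')$.
\end{itemize}
Indeed, the transpose of this projection maps the canonical basis to a subset of the canonical basis of $W_\IA(\lambda)\ten W_\IA(\lambda')$, by Bao--Wang \cite[Prop.~2.11]{BW}.

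\subsection{A criterion for semisimplicity}\label{ss:ss}

\begin{lemma}\hfill
\begin{enumerate}
\item Assume that the canonical maps $W_q(\lambda)\to W^\vee_q(\lambda)$ are all bijective at $h_0$. Then, $\cO_{q,B}$ is semisimple with simple objects $W_q(\lambda)$, and any lattice is a direct sum of lattices $W_\IA(\lambda)$.
\item The assumption holds if $h_0\in\IZ$.
\end{enumerate}
\end{lemma}
\begin{pf}
(1) Let $\lambda$ be a maximal weight of $\V\in\cO_{q,B}$. By (Q4) and its dual, there are maps $W_q(\lambda)\ten\V[\lambda]\to\V\to W^\vee_q(\lambda)\ten\V[\lambda]$ which are the identity in weight $\lambda$. Their composition is bijective, so the first term splits off. Iterating exhausts $\V$, since only finitely many weights lie above a given one. The module $W_q(\lambda)$ is simple, because its only singular line generates it. The same splitting works for lattices, since $W_\IA(\lambda)=W^\vee_\IA(\lambda)$ by Nakayama's lemma.

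(2) Here $q=\pm1$ and $[n]_{q_i}=q_i^{n-1}n$ (cf. \cite[33.2]{L}). Order the vertices of $B$. On the weight space of $W_q(\lambda)$ of weight $\nu=\lambda-\sum m_j\alpha_j$, set
\[f_i=\chi_iF_i\qquad e_i=\chi_i\,q_i^{\nu(\alpha_i^\vee)-1}E_i\qquad\text{where}\qquad\chi_i=q^{\sum_{j<i}m_j(\alpha_i,\alpha_j)}\]
Then $[e_i,f_j]=\delta_{ij}\alpha_i^\vee$, so that $W_q(\lambda)$ becomes a highest weight module with simple quotient $L_B(\lambda)$. The characters agree, hence $W_q(\lambda)$ is simple.
\end{pf}

\subsection{Braided Coxeter categories}\label{ss:cox}
For $B'\subseteq B$, let $\Mns(B,B')$ be the set of maximal nested sets on $B$ relative to $B'$ \cite[\S2]{ATL1}. A braided Coxeter category with trivial vertical joins \cite[\S\S3--4]{ATL1} consists of
\begin{itemize}
\item braided monoidal categories $\mathcal C_B$, $B\subseteq D$
\item monoidal functors $F_\F:\mathcal C_B\to\mathcal C_{B'}$, $\F\in\Mns(B,B')$, with $F_{\F\cup\F'}=F_{\F'}F_\F$
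\item monoidal isomorphisms $\Upsilon_{\G\F}:F_\F\Rightarrow F_\G$, which are transitive and compatible with unions
\item automorphisms $S_i$ of $F_{\{i\}}:\mathcal C_{\{i\}}\to\mathcal C_\emptyset$ which satisfy the braid relations, and the categorical form of the coproduct identity in (Q3).
\end{itemize}
The category $\IO_q$ has $\mathcal C_B=\cO_{q,B}$, the usual restriction functors, $\Upsilon=1$ and $S_i=q^\varkappa T_i$. As in \cite[\S13.9]{ATL1}, $\mathcal C_\emptyset$ is always taken to be the category of vector spaces.

An equivalence from such a category to $\IO_q$ consists of braided monoidal equivalences $H_B$, and monoidal isomorphisms $\gamma_\F:H_{B'}F_\F\Rightarrow\Res H_B$, such that $\gamma_{\{i\}}$ intertwines the $S_i$ and
\begin{equation}\label{eq:gamma}
\gamma_{\F\cup\F'}=\gamma_\F\gamma_{\F'}\qquad\qquad\gamma_\F=\gamma_\G\Upsilon_{\G\F}
\end{equation}

\section{Differential equations with a parameter}\label{s:ode}

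In this section, $E$ is a finite--dimensional Hermitian space with a fixed orthonormal basis. Here and below, a statement holds \emph{for small $h$} if it holds for $|h|$ less than a bound which may depend on the finite--dimensional data at hand.

\subsection{Wave operators}\label{ss:wave}
Let $\Lambda$ be a real diagonal matrix, $C\in\End(E)$, and consider
\begin{equation}\label{eq:ode}
\frac{dY}{dz}=\Big(\Lambda+\frac{hC}{z}\Big)Y
\end{equation}
If no two eigenvalues of $hC$ differ by a non--zero integer, there is a unique solution $G_C(z\Lambda)z^{hC}$ with $G_C$ entire and $G_C(0)=1$. It is meromorphic in $h$. For $s>0$, set $U_C(s)=G_C(\iota s\Lambda)s^{hC}$, so that $U_C'=(\iota\Lambda+hC/s)U_C$.

Call a pair $(C,C')$ \emph{transverse} at $\Lambda$ if $(C-C')_{ab}=0$ whenever $\Lambda_a=\Lambda_b$. This is an open condition on $\Lambda$. Dividing the non--zero entries of $C-C'$ by $\iota(\Lambda_a-\Lambda_b)$ then gives a matrix $P$, smooth in $\Lambda$, with $[\iota\Lambda,P]=C-C'$.

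\begin{proposition}
For transverse pairs and small $h$, the limit
\[M_{C,C'}(\Lambda)=\lim_{s\to\infty}U_C(s)^{-1}U_{C'}(s)\]
exists locally uniformly in $\Lambda$, and has the following properties.
\begin{enumerate}
\item $M_{C,C''}=M_{C,C'}M_{C',C''}$.
\item $M_{C,C'}(r\Lambda)=r^{hC}M_{C,C'}(\Lambda)r^{-hC'}$ for $r>0$.
\item $M_{C,C'}(\Lambda)$ is natural with respect to linear maps which intertwine $\Lambda,C,C'$. If $Z$ commutes with $\Lambda,C,C'$, it is unchanged by adding $Z$ to both $C$ and $C'$ or, for $Z$ real diagonal, to $\Lambda$.
\item $M_{C,C'}$ is locally H\"older continuous in $\Lambda$, with exponent $1/3$.
\end{enumerate}
\end{proposition}
\begin{pf}
Let $\epsilon=|h|\max(\|C\|,\|C'\|)$, and assume $\epsilon\le1/6$. Since $\iota\Lambda$ is skew--Hermitian, $U_C^{\pm1}$ and $U_{C'}^{\pm1}$ are $O(s^\epsilon)$ as $s\to\infty$, locally uniformly in $\Lambda$. Set
\begin{equation}\label{eq:Ms}
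M_s=U_C(s)^{-1}(1-hP/s)U_{C'}(s)
\end{equation}
The terms of order $1/s$ cancel in its derivative, and leave
\[\partial_sM_s=s^{-2}U_C^{-1}\big(hP+h^2(CP-PC')\big)U_{C'}=O(s^{2\epsilon-2})\]
Thus the limit $M$ exists, and $M-M_s=O(s^{2\epsilon-1})$. Properties (1)--(3) are immediate from the definition.

For (4), let $\partial$ be a derivative in $\Lambda$. From $\partial_s(U^{-1}\partial U)=\iota U^{-1}(\partial\Lambda)U$ we get $U^{-1}\partial U=O(s^{1+2\epsilon})$ for $U=U_C,U_{C'}$, and therefore $\partial M_s=O(s^{1+2\epsilon})$. If $\Lambda$ moves by $\delta$, then $M$ moves by $O(s^{2\epsilon-1}+\delta s^{1+2\epsilon})$. Take $s=\delta^{-1/2}$.
\end{pf}

\subsection{Solutions at infinity}\label{ss:inf}
Assume now that $(C,C^0)$ is transverse at $\Lambda$, and that $C^0$ is a scalar on each eigenspace of $\Lambda$. Then, \eqref{eq:ode} has a unique formal solution $\widehat G(z)e^{z\Lambda}z^{hC^0}$ with $\widehat G=\sum_{k\geq0}G_kz^{-k}$ and $G_0=1$. Indeed, the recursion
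\[[\Lambda,G_{k+1}]=-kG_k-hCG_k+hG_kC^0\]
determines the off--diagonal blocks of $G_{k+1}$ and, for $k\geq1$, the diagonal blocks of $G_k$, as polynomials in $h$.

The singular directions of $\widehat G$ are real. By Borel summation \cite[Ch.~8--9]{Ba}, there are therefore, for every $h\in\IC$, fundamental solutions
\[Y_\pm(z)=G_\pm(z)e^{z\Lambda}(\mp\iota z)^{hC^0}\]
such that $G_\pm$ is asymptotic to $\widehat G$ as $z\to\infty$ in the closed half--plane $\pm\operatorname{Im}z\geq0$. Powers are taken with the principal branch.

\begin{lemma}
$Y_\pm$ are entire in $h$ and, for small $h$,
\[Y_\pm(z)=G_C(z\Lambda)(\mp\iota z)^{hC}M_{C,C^0}(\pm\Lambda)\]
In particular, $M_{C,C^0}(\Lambda)$ is meromorphic in $h\in\IC$. It is regular and invertible if no two eigenvalues of $hC$ differ by a non--zero integer.
\end{lemma}
\begin{pf}
Let $\Psi(s)$ be the solution of $\Psi'=(\iota\Lambda+hC/s)\Psi$ with $\Psi(1)=1$, which is entire in $h$, and $G^N$ the truncation of $\widehat G$ at order $N$. With $\epsilon=|h|\max(\|C\|,\|C^0\|)$, the derivative of $\Psi(s)^{-1}G^N(\iota s)e^{\iota s\Lambda}s^{hC^0}$ is $O(s^{2\epsilon-N-1})$. This function therefore converges uniformly on the disk $2\epsilon\le N-1$, and its limit is $Y_+(\iota)$. For small $h$, the factor $G^N$ may be dropped, and the limit is $U_C(1)M_{C,C^0}(\Lambda)$. The case of $Y_-$ follows by changing the signs of $z$ and $\Lambda$.
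\end{pf}

\subsection{Resonances}\label{ss:res}
Let $h_0\in\IQ^\times$, and let $C$ be semisimple, with eigenvalues which differ by integers. Order these by $c\prec c'$ if $h_0(c'-c)>0$, and let $p_c$ be the projection onto the eigenspace $E_c$. Consider an equation $zY'=(hC+zX(z,h))Y$, with $X$ holomorphic near $(0,h_0)$. Let $Y_0=(1+O(z))z^{hC}$ be its Frobenius solution for $h\neq h_0$, and set
\[\cL=\{v\in E\ten\IF\ |\ Y_0v\text{ is regular at }h_0\}\qquad\quad
\cL_{\succeq c}=\cL\cap\bigoplus_{c'\succeq c}E_{c'}\ten\IF\]

\begin{lemma}\hfill
\begin{enumerate}
\item $p_c(\cL_{\succeq c})=E_c\ten\IA$. In particular, if $\cL$ is stable under all $p_c$, then $\cL=E\ten\IA$.
\item If $v\in\cL_{\succeq c}$, then $z^{-h_0c}\,(Y_0v)|_{h=h_0}$ grows at most like a power of $\log z$ as $z\to0^+$.
\end{enumerate}
\end{lemma}
\begin{pf}
We use the Poincar\'e--Dulac normal form. Look for a gauge transformation $\wt G=1+\sum_{k\geq1}\wt G_kz^k$ such that $Y=\wt GZ$ turns the equation into
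\[zZ'=\Big(hC+\sum_{k\geq1}N_kz^k\Big)Z\]
This prescribes $(k-h\ad C)\wt G_k+N_k$ in terms of earlier coefficients. Solve for $N_k$ on the $k$--eigenspace of $h_0\ad C$, and for $\wt G_k$ on the other eigenspaces. All coefficients are regular at $h_0$, only finitely many $N_k$ are non--zero, and $\wt G$ converges near $(0,h_0)$ by the usual majorants.

Each $N_k$ strictly raises the order $\prec$. The Frobenius solution of the new equation is therefore $u(z)z^{hC}$, where $u$ is a polynomial with coefficients in $\IF$, and $u-1$ strictly raises $\prec$. If $Z$ is the solution with $Z(1)=1$, then $Y_0=\wt GZu(1)$, and $\wt GZ$ is regular and invertible at $h_0$. Hence $\cL=u(1)^{-1}(E\ten\IA)$, which gives (1). At $h_0$, $Z=z^{h_0C}z^{\sum N_k}$, which gives (2).
\end{pf}

\section{The Casimir connection and its twists}\label{s:cas}

In this section, we show that taking horizontal sections is a monoidal functor which is compatible with restriction to Levi subalgebras. For formal $h$, constructions of this kind are carried out in \cite{TL2,ATL2}.

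\subsection{Horizontal sections}\label{ss:hor}
For $x\in\IR^D$ and $\alpha=\sum m_i\alpha_i$, set $\alpha(x)=\sum m_ix_i$. If $B'\subseteq B$, regard $\IR_{>0}^{B\setminus B'}$ as a subset of $\IR^D$, and consider on it the connection
\[\nabla_{B/B'}=d-h\sum_{\alpha\in\sR_B^+\setminus\sR_{B'}}\K_\alpha\,d\log\alpha\]
with values in $V\in\cO_B$. The sum is finite on each weight space. The normally ordered Casimir connection $\nabla_B=\nabla_{B/\emptyset}$ is flat \cite{FMTV,ATL2}. So is its limit $\nabla_{B/B'}$, which commutes with $\fl_{B'}$ by \ref{ss:km}.

Let $H_B(V)$ be the direct sum over $\nu$ of the spaces of horizontal sections of $\nabla_B$ with values in $V[\nu]$. Evaluation at a point identifies $H_B(V)$ with $V$, and two such identifications differ by an invertible entire function of $h$. We may therefore speak of meromorphic, regular or entire families of maps between these spaces, always on each weight space, and of $H_B(V)_\IA\subset H_B(V)_\IF$. Identities between meromorphic families need only be checked for small $h$. All our constructions are natural in the modules, so that these may be assumed to be simple.

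\subsection{De Concini--Procesi solutions}\label{ss:dcp}
Let $\F\in\Mns(B,B')$. Each $A\in\F$ which is not contained in $B'$ has a unique vertex $i_A$ lying in no smaller element of $\F$, and these vertices exhaust $B\setminus B'$. Define coordinates $u_A$ by $x_{i_A}=\prod_{A\subseteq A'\in\F}u_{A'}$. Since roots have connected support, each $\alpha\in\sR_B^+\setminus\sR_{B'}$ is a monomial in $u$ times a unit at $u=0$. Thus, $\nabla_{B/B'}$ has logarithmic poles along the coordinate hyperplanes. Its residues there are $h$ times commuting semisimple operators with integer eigenvalues. For $h\notin\IQ^\times$, it therefore has a unique fundamental solution \cite{DCP}
\[\Psi_\F=G_\F(u)\prod_Ax_{i_A}^{h(\K_A-\K_{A\setminus i_A})}\]
with $G_\F$ holomorphic at $0$ and $G_\F(0)=1$. It is meromorphic in $h$, equal to $1$ at $h=0$, and commutes with $\fl_{B'}$. Set $\Upsilon_{\G\F}=\Psi_\G^{-1}\Psi_\F$.

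If $\F'\in\Mns(B',B'')$, $y\in\IR_{>0}^{B\setminus B'}$ and $y'\in\IR_{>0}^{B'\setminus B''}$, then
\[\Psi_{\F\cup\F'}(y,ry')=(1+O(r))\,\Psi_\F(y)\Psi_{\F'}(ry')\qquad\text{as }r\to0\]
Indeed, $r$ rescales the coordinates attached to the connected components of $B'$. The connection induced on their zero locus is the commuting sum of $\nabla_{B/B'}$ and $\nabla_{B'/B''}$, so $G_{\F\cup\F'}$ restricts there to $G_\F G_{\F'}$ by uniqueness. This proves the claim near $u=0$, and parallel transport extends it to all $y,y'$.

Define $\gamma_\F:H_{B'}(V)\to H_B(V)$ by $\gamma_\F(\Psi_{\F'}v)=\Psi_{\F\cup\F'}v$, where $\F'\in\Mns(B',\emptyset)$. Then
\begin{equation}\label{eq:gas}
(\gamma_\F\psi)(y,ry')=(1+O(r))\,\Psi_\F(y)\,r^{h\K_{B'}}\psi(y')
\end{equation}
It follows that $\gamma_\F$ is independent of $\F'$, and that \eqref{eq:gamma} holds.

\subsection{Monodromy}\label{ss:mon}
Let $i\in B$. Conjugation by $\wt s_i$ maps $\K_\alpha$ to $\K_{s_i\alpha}$ if $\alpha\ne\alpha_i$, and $\K_{\alpha_i}$ to $\K_{\alpha_i}+d_i\alpha_i^\vee$. Hence, if $\psi\in H_B(V)$, then
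\[(-x_i)^{-hd_i\alpha_i^\vee}\,\wt s_i\,\psi(s_ix)\]
is horizontal on the reflected chamber, where $s_i$ acts on $\IR^B$ by $\alpha(s_ix)=(s_i\alpha)(x)$. Let $\sigma_i\psi\in H_B(V)$ be its continuation around the wall $x_i=0$, along a path on which $\arg(-x_i)$ increases by $\pi$. The operator $\sigma_i$ is entire in $h$ and invertible.

The first factor corrects the failure of equivariance caused by normal ordering (cf. \cite{ATL2}). In finite type, let $t_\alpha\in\h$ be dual to $\alpha$. The gauge transformation $\prod_{\alpha>0}\alpha^{ht_\alpha/2}$ turns $\nabla_D$ into the usual equivariant Casimir connection, and $q^{t_{\alpha_i}/2}\sigma_i=q^{t_\rho/2}\sigma_iq^{-t_\rho/2}$ into the generators of its monodromy. The two representations are therefore equivalent.

\begin{lemma}
If $B=\{i\}$, and $H_B(V)=V$ by evaluation at $1$, then $\sigma_i=q^{\K_{\alpha_i}}\wt s_i$. In general, $\sigma_i\gamma_\F=\gamma_\F\sigma_i$ for any $\F\in\Mns(B,\{i\})$.
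\end{lemma}
\begin{pf}
In rank one, $\psi=x_i^{h\K_{\alpha_i}}v$, and the reflected section is $(-x_i)^{h\K_{\alpha_i}}\wt s_iv$. In general, $\gamma_\F\psi=G(x)\psi(x_i)$, where $G$ is holomorphic near the wall and equal to $\Psi_\F$ on it. Then $\sigma_i\gamma_\F\psi=\wt s_iG(s_ix)\wt s_i^{-1}\cdot\sigma_i\psi$. The first factor is again $\Psi_\F$ on the wall, since $\Psi_\F$ commutes with $\wt s_i$.
\end{pf}

\subsection{The joint KZ--Casimir system}\label{ss:joint}
Fix $B$, and write $\Omega=\Omega^B$. Choose $\varpi_i^\vee\in\h$ with $\alpha_j(\varpi_i^\vee)=\delta_{ij}$, and let $x\in\IR^D$ act on weight $\nu$ by $\sum x_i\operatorname{Re}\nu(\varpi_i^\vee)$. For $x\in\IR^B_{>0}$ and real $t_1>\dots>t_n$, consider on a weight space of $V_1\ten\cdots\ten V_n$ the operators
\[\Lambda=\sum_at_ax^{(a)}\qquad\quad C=\sum_{a<b}\Omega_{ab}\qquad\quad C^0=\sum_{a<b}\Omega^0_{ab}\]
and the $1$--forms
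\begin{align*}
\omega&=\sum_{a<b}\Omega_{ab}\,d\log(t_a-t_b)+\sum_{\alpha\in\sR_B^+}\Delta^{(n)}(\K_\alpha)\,d\log\alpha\\
\omega^0&=\sum_{a<b}\Omega^0_{ab}\,d\log(t_a-t_b)+\sum_{\alpha\in\sR_B^+}\sum_a\K_\alpha^{(a)}\,d\log\alpha
\end{align*}
For $\alpha\in\sR_B$, set $\phi_{ab}^\alpha=(t_a-t_b)\alpha(x)$. Then $[\Lambda,\Omega_{ab}^\alpha]=\phi^\alpha_{ab}\Omega^\alpha_{ab}$, so $(C,C^0)$ is transverse, with $P=\sum\Omega_{ab}^\alpha/\iota\phi_{ab}^\alpha$. Moreover,
\begin{equation}\label{eq:key}
\omega-\omega^0=\sum_{a<b}\sum_{\alpha\in\sR_B}\Omega_{ab}^\alpha\,d\log\phi_{ab}^\alpha=[\iota\,d\Lambda,P]
\end{equation}
In particular $d\Lambda\wedge\omega+\omega\wedge d\Lambda=0$, and $d-\iota\,d\Lambda-h\omega$ is flat \cite{FMTV}.

\begin{proposition}
For small $h$, multiplication by $M_{C,C^0}(\Lambda)\prod_{a<b}(t_a-t_b)^{h\Omega^0_{ab}}$ defines a natural isomorphism
\[\sJ_n(t):H_B(V_1)\ten\cdots\ten H_B(V_n)\to H_B(V_1\ten\cdots\ten V_n)\]
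which solves the KZ equations $d\sJ_n=h\sum_{a<b}\Omega_{ab}\,d\log(t_a-t_b)\,\sJ_n$. It is meromorphic in $h\in\IC$, regular and invertible for $h\notin\IQ^\times$, and equal to $1$ at $h=0$.
\end{proposition}
\begin{pf}
Let $d$ be the differential in $(t,x)$. We claim that
\[dU_C=(\iota s\,d\Lambda+h\omega)U_C-hU_C\,\omega\]
The pull--back of $d-\iota\,d\Lambda-h\omega$ under $(s,t,x)\mapsto(st,x)$ is flat, so the difference of the two sides solves the same equation in $s$ as $U_C$. Since $[\omega,C]=0$, it is $O(s)s^{hC}$ as $s\to0$, and therefore zero. The same identity holds for $C^0,\omega^0$. By \eqref{eq:Ms} and \eqref{eq:key},
\[dM_s-h\omega M_s+hM_s\omega^0=U_C^{-1}\big(h(\omega^0-\omega)+h[\iota\,d\Lambda,P]+O(1/s)\big)U_{C^0}=O(s^{2\epsilon-1})\]
locally uniformly in $(t,x)$. Thus $dM=h\omega M-hM\omega^0$, which is the first assertion.

Call $(t,x)$ \emph{generic} if the eigenspaces of $\Lambda$ on each weight space are the subspaces $V_1[\nu_1]\ten\cdots\ten V_n[\nu_n]$. For simple $V_a$ such points are dense, and Lemma \ref{ss:inf} gives the last assertion at these points. It follows at all others by parallel transport.
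\end{pf}

Set $J=J_B=\sJ_2(1,0)$. This is multiplication by $J_B(x)=M_{\Omega,\Omega^0}(x^{(1)})$.

\subsection{The twist equation}\label{ss:twist}

\begin{proposition}
Let $t'$ be obtained from $t$ by merging $t_a$ and $t_{a+1}$, and regard $V_a\ten V_{a+1}$ as a single factor in $\sJ_{n-1}(t')$. For small $h$,
\[\lim_{t_a-t_{a+1}\to0}(t_a-t_{a+1})^{-h\Omega_{a,a+1}}\,\sJ_n(t)=\sJ_{n-1}(t')\,J_{a,a+1}\]
Consequently, the KZ associator $\Phi_B$ satisfies
\begin{equation}\label{eq:twist}
J_{1,23}\,J_{23}=\Phi_B\,J_{12,3}\,J_{12}
\end{equation}
\end{proposition}
\begin{pf}
Set $u=t_a-t_{a+1}$ and $C'=C^0+\Omega_{a,a+1}-\Omega^0_{a,a+1}$, so that $M_{C,C^0}=M_{C,C'}M_{C',C^0}$. Both $C^0-\Omega^0_{a,a+1}$ and $\Lambda-ux^{(a)}$ commute with $\Omega_{a,a+1}$. Parts (2) and (3) of Proposition \ref{ss:wave} then give
\[M_{C',C^0}=u^{h\Omega_{a,a+1}}J_{a,a+1}\,u^{-h\Omega^0_{a,a+1}}\]
The pair $(C,C')$ remains transverse at $u=0$. There, $\Omega_{a,a+1}$ commutes with $\Lambda,C,C'$, so $M_{C,C'}$ is the wave operator for $n-1$ points, and commutes with $\Omega_{a,a+1}$. By part (4), setting $u=0$ in $M_{C,C'}$ causes an error $O(u^{1/3})$, which still tends to zero after conjugation by $u^{h\Omega_{a,a+1}}$. This proves the limit.

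Now take $t=(1,1-u,0)$. By definition \cite{Dr}, $\Phi_B=\Psi_1^{-1}\Psi_0$, where $\Psi_0\sim u^{h\Omega_{12}}$ and $\Psi_1\sim(1-u)^{h\Omega_{23}}$ are the solutions of the KZ equation normalised at $u=0$ and $u=1$. We have just shown that $\sJ_3=\Psi_0J_{12,3}J_{12}=\Psi_1J_{1,23}J_{23}$.
\end{pf}

Thus, $(H_B,J_B)$ is a monoidal functor on Drinfeld's braided category $(\cO_B,\Phi_B,(1\,2)q^\Omega)$.

\subsection{Relative twists}\label{ss:rel}
For $\F\in\Mns(B,B')$, $y\in\IR_{>0}^{B\setminus B'}$ and small $h$, set
\[J_\F=\Delta(\Psi_\F(y))^{-1}\cdot M_{\Omega^B,\Omega^{B'}}(y^{(1)})\cdot\Psi_\F(y)\ten\Psi_\F(y)\]
Each factor commutes with $\fl_{B'}$.

\begin{proposition}
The following holds
\begin{equation}\label{eq:rel}
J_B\circ\gamma_\F\ten\gamma_\F=\gamma_\F\circ J_\F\circ J_{B'}
\end{equation}
In particular, $J_\F$ is independent of $y$, and meromorphic in $h$.
\end{proposition}
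\begin{pf}
Let $x=(y,ry')$. The pair $(\Omega^B,\Omega^{B'})$ is transverse at $x^{(1)}$ for all $r\geq0$, and $y^{(1)}$ commutes with $\Omega^{B'}$. By Proposition \ref{ss:wave},
\[J_B(x)=\big(M_{\Omega^B,\Omega^{B'}}(y^{(1)})+O(r^{1/3})\big)J_{B'}(ry')\]
By naturality, $J_{B'}$ commutes with $\Psi_\F(y)\ten\Psi_\F(y)$. Apply both sides of \eqref{eq:rel} to $\psi_1\ten\psi_2$, and use \eqref{eq:gas}. For small $h$, the difference is a horizontal section which is $O(r^{1/4})$ at $x$. It vanishes, since the exponents at $r=0$ are $O(h)$.
\end{pf}

\section{The action of the quantum group}\label{s:action}

In this section, we construct an action of $U_q\fl_B$ on $H_B(V)$ which is meromorphic in $h$, and then show that it has no poles.

\subsection{Stokes matrices}\label{ss:stokes}
Consider the operator $\cR=J_{21}^{-1}q^\Omega J$ on $H_B(V_1)\ten H_B(V_2)$, and let $\cR_\beta$ be its component of weight $(\beta,-\beta)$. For generic $x$, let $Y_\pm$ be the solutions of $Y'=(x^{(1)}+h\Omega/z)Y$ given by \ref{ss:inf}, and identify $H_B(V_a)$ with $V_a$ by evaluation at $x$.

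\begin{proposition}\hfill
\begin{enumerate}
\item $Y_+=Y_-\cR$ on $\IR_{<0}$, and $Y_+=Y_-\cR_{21}^{-1}$ on $\IR_{>0}$. In particular, $\cR$ is entire in $h$.
\item $\cR_0=q^{\Omega^0}$, and $\cR_\beta=0$ unless $\beta\in\sQ_+$.
\end{enumerate}
\end{proposition}
\begin{pf}
Since $J_{21}=M_{\Omega,\Omega^0}(x^{(2)})=M_{\Omega,\Omega^0}(-x^{(1)})$, (1) follows from Lemma \ref{ss:inf}. It implies that, as $z\to-\infty$,
\[e^{zx^{(1)}}(\iota z)^{h\Omega^0}\,\cR\,(-\iota z)^{-h\Omega^0}e^{-zx^{(1)}}=G_-^{-1}G_+\longrightarrow1\]
Hence $\cR_0=q^{\Omega^0}$, and $\cR_\beta=0$ if $\beta(x)<0$. If $\beta\notin\sQ_+$, there is a generic $x$ with $\beta(x)<0$.
\end{pf}

\subsection{Rank one}\label{ss:one}
Let $B=\{i\}$, and let $\IC^2\in\cO_B$ be the module with weights $\pm\alpha_i/2$. By Proposition \ref{ss:stokes}, there are natural operators $E_i,F_i$ on $H_B(V)$, of weights $\pm\alpha_i$, such that
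\begin{equation}\label{eq:EF}
\begin{split}
\cR_{V,\IC^2}&=q^{\Omega^0}\big(1+(q_i-q_i^{-1})E_i\ten f_i\big)\\
\cR_{\IC^2,V}&=q^{\Omega^0}\big(1+(q_i-q_i^{-1})e_i\ten F_i\big)
\end{split}
\end{equation}
They are meromorphic in $h$, and regular at $h=0$, where $\cR=1$. For a natural operator $X$ on $H_B$, write $\Delta_J(X)=J^{-1}X_{V_1\ten V_2}J$.

\begin{lemma}
$\Delta_J(E_i)$ and $\Delta_J(F_i)$ are given by \eqref{eq:cop}, and $[E_i,F_i]=(K_i-K_i^{-1})/(q_i-q_i^{-1})$. Moreover, $E_i=e_i$ and $F_i=f_i$ if $V=\IC^2$, or if $h=0$.
\end{lemma}
\begin{pf}
By \eqref{eq:twist} and the hexagon identities for $\Phi_B$ \cite{Dr}, $(\Delta_J\ten1)\cR=\cR_{13}\cR_{23}$ and $(1\ten\Delta_J)\cR=\cR_{13}\cR_{12}$. Taking $V_3=\IC^2$ in the first, and $V_1=\IC^2$ in the second, gives \eqref{eq:cop}.

On $\IC^2\ten\IC^2$, $\cR=q^{\Omega^0}(1+a\,e_i\ten f_i)$ for a scalar $a$. The conjugate operators $(1\,2)\cR$ and $(1\,2)q^\Omega$ have traces $aq_i^{-1/2}$ and $q_i^{1/2}-q_i^{-3/2}$ on the zero weight space. Thus $a=q_i-q_i^{-1}$, which settles the case $V=\IC^2$.

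The remaining claims hold on $\IC^2$ and on one--dimensional modules, and pass to tensor products by \eqref{eq:cop}. Any simple module is a summand of such a product.
\end{pf}

\subsection{Arbitrary rank}\label{ss:any}
For $i\in B$, transport $E_i,F_i$ from $H_{\{i\}}(V)$ to $H_B(V)$ by $\gamma_\F$, where $\F\in\Mns(B,\{i\})$. The result is independent of $\F$, because $\Upsilon_{\G\F}$ is $\fl_{\{i\}}$--linear. By \eqref{eq:gamma}, every $\gamma_\F:H_{B'}(V)\to H_B(V)$ intertwines $E_i$ and $F_i$ for $i\in B'$.

\begin{proposition}
Over the field of meromorphic functions of $h$, the operators $E_i,F_i$ define an integrable action of $U_q\fl_B$ on $H_B(V)$, such that
\begin{enumerate}
\item $J$ and $\sJ_n(t)$ are $U_q\fl_B$--linear
\item $H_B(L_B(\lambda))\cong L_q(\lambda)$
\item $\cR=R$ and $\sigma_i=T_i$.
\end{enumerate}
\end{proposition}
\begin{pf}
For $\F\in\Mns(B,\{i\})$, the map $J_\F$ is $\fl_{\{i\}}$--linear, and therefore commutes with $E_i,F_i$. By \eqref{eq:rel} and Lemma \ref{ss:one}, $\Delta_J(E_i)$ and $\Delta_J(F_i)$ are given by \eqref{eq:cop} for any $B$.

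Let $i\ne j$ and $X=[E_i,F_j]$. Then $\Delta_J(X)=X\ten K_i+K_j^{-1}\ten X$ and, since $X$ is natural, $\cR\Delta_J(X)=\Delta_J^{21}(X)\cR$. Compare the components of weight $(\alpha_i-\alpha_j,0)$. Since $\cR_{\alpha_i-\alpha_j}=0$, we get
\[q^{\Omega^0}(X\ten K_i)=(X\ten K_j^{-1})q^{\Omega^0}\]
The left--hand side is $(X\ten K_i^2K_j^{-1})q^{\Omega^0}$. Hence $X\ten(K_i^2-1)=0$ on all pairs of modules, and $X=0$.

By the relations obtained so far, a Serre element $X^+$ in the $E_i$ commutes with all $F_k$, and a Serre element $X^-$ in the $F_i$ commutes with all $E_k$ \cite[Ch.~4]{J}. The space $H_B(L_B(\lambda))$ is generated by $v_\lambda$ under the $F_k$, and the joint kernel of the $E_k$ is spanned by $v_\lambda$, because both statements hold at $h=0$. The first shows that $X^+=0$. If $w$ is of maximal weight among the vectors with $X^-w\ne0$, then $X^-w$ contradicts the second. Thus $X^-=0$.

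We have therefore an action, which is integrable since the $\alpha_i$--strings of weights are finite. It satisfies (2) by (Q1), and (1) for $J$. The claim for $\sJ_n$ follows by induction from Proposition \ref{ss:twist}, since a solution of the KZ equations is determined by the limit computed there.

Both $\cR$ and $R$ intertwine $\Delta$ and $\Delta^{21}$, and act as $q^{\Omega^0}$ on $v_\lambda\ten H_B(V)$. This subspace generates $L_q(\lambda)\ten H_B(V)$, so $\cR=R$.

By Lemma \ref{ss:mon}, it suffices to prove that $\sigma_i=T_i$ for $B=\{i\}$. Set $Z=\varkappa+\K_{\alpha_i}$ and $S=q^\varkappa\sigma_i=q^Z\wt s_i$. The operator $Z$ is the sum of a central element and an element of $\h$, so that $Z^{(1)}+Z^{(2)}$ commutes with $\Omega$ and $J$. Moreover, $\Delta(Z)=Z^{(1)}+Z^{(2)}+\Omega$, and $\wt s_i\ten\wt s_i$ conjugates $J$ to $J_{21}$ by Proposition \ref{ss:wave} (3). Therefore
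\[\Delta_J(S)=J^{-1}q^\Omega J_{21}\cdot S\ten S=R_{21}\cdot S\ten S\]
By (Q3), $q^\varkappa T_i$ satisfies the same identity. On the standard basis $u_\pm$ of $\IC^2$, both $\sigma_i$ and $T_i$ map $u_+$ to $-q_iu_-$, and $u_-$ to $u_+$. Both are trivial on one--dimensional modules. They therefore agree on tensor products of these, and so on all modules.
\end{pf}

\subsection{Divided powers}\label{ss:div}

\begin{theorem}
The operators $E_i^{(r)}$ and $F_i^{(r)}$ on $H_B(V)$ are entire functions of $h$.
\end{theorem}
\begin{pf}
Fix $h_0$, and let $\ell\in\{1,2,\dots,\infty\}$ be the order of $q_i^2$ at $h_0$. The operator $T_i=\sigma_i$ is entire and invertible. By (Q3), $E_i^{(r)}$ has a pole at $h_0$ on some weight space of $H_B(V)$ if, and only if, $F_i^{(r)}$ does. In that case, $E_i^{(r)}\ten F_i^{(r)}$ has a pole of order at least two on $H_B(V)^{\ten2}$.

On the other hand, $\Theta_{r\alpha_i}=q^{-\Omega^0}\cR_{r\alpha_i}$ is entire. If $r\le\ell$, the scalar in (Q2) vanishes to order at most one at $h_0$. Thus, $E_i^{(r)}$ and $F_i^{(r)}$ are regular for $r\le\ell$.

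If $\ell<\infty$ and $r=a\ell+b$ with $0\le b<\ell$, then $[r]_{q_i}!$ and $[b]_{q_i}!\,([\ell]_{q_i}!)^a$ vanish to the same order at $h_0$. Hence $E_i^{(r)}$ is equal to $E_i^{(b)}(E_i^{(\ell)})^a$ up to a unit in $\IA$, and likewise for $F_i^{(r)}$.
\end{pf}

Thus, $H_B(V)_\IA$ is a lattice at any $h_0$, and $H_B$ is a functor $\cO_B\to\cO_{q,B}$ for every $h\in\IC$. Together with Proposition \ref{ss:any}, this proves Theorem \ref{ss:B} (1).

\subsection{Duality}\label{ss:dual}
The operators $\K_\alpha$ are self--adjoint for a non--degenerate contravariant form on $V$. The latter therefore gives a perfect pairing between the spaces $H_B(V)$ at $h$ and at $-h$.

\begin{lemma}
$E_i^{(r)}$ at $-h$ is adjoint to $F_i^{(r)}$ at $h$.
\end{lemma}
\begin{pf}
Let $X^*$ denote the adjoint of $X(-h)$. By uniqueness of the normalised solutions, $\Psi_\F^*=\Psi_\F^{-1}$, and $U_\Omega^*$ is the inverse of the solution $U_\Omega$ attached to $-\Lambda$. The first identity shows that $\gamma_\F$ preserves the pairings, and reduces the claim to rank one. The second gives $J^*=J_{21}^{-1}$, and therefore $\cR^*=\cR_{21}^{-1}$. By \eqref{eq:EF}, this means that $E_i^*=F_i$.
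\end{pf}

\section{Horizontal sections and Weyl modules}\label{s:weyl}

In this section, we identify the modules $H_B(L_B(\lambda))$. Since $\fl_B$ is itself a Kac--Moody algebra, and the condition on $\gcd(d_i)$ plays no role here, we may take $B=D$ and drop it from the notation.

\subsection{A filtration on tensor products}\label{ss:filt}
Let $V_1,\dots,V_n$ be simple, and let $V_1\ten\cdots\ten V_n=\bigoplus_cV^c$ be the decomposition into eigenspaces of $C=\sum_{a<b}\Omega_{ab}$. These are $\g$--submodules. Let $(t,x)$ be generic.

\begin{proposition}
Let $h_0\in\IQ^\times$, and $\cL=\sJ_n(t)\big(H(V_1)_\IA\ten\cdots\ten H(V_n)_\IA\big)$. After evaluation at $x$, each weight space of $\cL$ is the module attached in \ref{ss:res} to the Frobenius solution $U_C$. In particular, $p_c(\cL_{\succeq c})=H(V^c)_\IA$, and at $h_0$ the module $H(V_1)\ten\cdots\ten H(V_n)$ has a filtration by submodules with quotients $H(V^c)$.
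\end{proposition}
\begin{pf}
By Lemma \ref{ss:inf}, $U_C(s)M_{C,C^0}=Y_+(\iota s)$ is regular and invertible at $h_0$. Thus, $U_Cv$ is regular if, and only if, $M_{C,C^0}^{-1}v$ is. The rest follows from Lemma \ref{ss:res}, since the $\cL_{\succeq c}$ are saturated in $\cL$ and stable under the divided powers.
\end{pf}

If $h_0\notin\IQ^\times$, then $\sJ_n(t)$ is an isomorphism onto $\bigoplus_cH(V^c)$.

\subsection{Singular vectors}\label{ss:sing}

\begin{theorem}
If $h\notin\IQ_{>0}$, the singular vectors in $H(L(\lambda))$ are the multiples of $v_\lambda$.
\end{theorem}

This is clear for $h=0$. The proof for $h\notin\IQ_{\geq0}$ is given in \ref{ss:bound}--\ref{ss:fuchs}. Fix such a value, and assume that some $H(L(\lambda))$ has a non--zero singular vector of weight $\lambda-\beta$, with $\beta\ne0$. Choose $\beta$ of minimal height as $\lambda$ ranges over \emph{all} dominant integral weights. For any such $\lambda$, set
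\[\Sigma(\lambda)=\{\text{singular vectors in }H(L(\lambda))[\lambda-\beta]\}\qquad\text{and}\qquad k(\lambda)=\dim\Sigma(\lambda)\]
The function $k$ is not identically zero. It is bounded by the corresponding weight multiplicity of a Verma module, which is independent of $\lambda$.

\subsection{A bound on $\beta$}\label{ss:bound}

\begin{lemma}
The integer $b=\frac12(\beta,\beta)-(\rho,\beta)$ is negative.
\end{lemma}
\begin{pf}
The inclusion $H(L(\lambda))_\IA\subseteq W_\IA^\vee(\lambda)$ specialises to a map $\varphi:H(L(\lambda))\to W_q^\vee(\lambda)$. Its kernel contains $\Sigma(\lambda)$ but not $v_\lambda$, and the vectors of maximal weight in $\Ker\varphi$ are singular. By minimality of $\beta$, $\Ker\varphi$ is zero in weights greater than $\lambda-\beta$, and equal to $\Sigma(\lambda)$ in weight $\lambda-\beta$. This has two consequences.
\begin{itemize}
\item[(a)] $k(\lambda)=0$ if, and only if, $H(L(\lambda))_\IA$ and $W_\IA^\vee(\lambda)$ agree in weight $\lambda-\beta$. They always agree in greater weights. This is Nakayama's lemma.
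\item[(b)] If $k(\lambda)>0$, then $\lambda-\beta$ is dominant, since $\Ker\varphi$ is stable under the $T_i$.
\end{itemize}

Let $V_1=L(\lambda)$, $V_2=L(\lambda')$ and $c=(\lambda,\lambda')$. By \ref{ss:km}, $V^c=L(\lambda+\lambda')$ and, if $h<0$, $c$ is the least eigenvalue for $\prec$. By \ref{ss:filt}, in both the rational and the non--rational case, the projection $p_cJ$ maps $H(L(\lambda))_\IA\ten H(L(\lambda'))_\IA$ onto $H(L(\lambda+\lambda'))_\IA$. Comparing with (Q5) and using (a), we find that
\[k(\lambda)=k(\lambda')=0\quad\Longrightarrow\quad k(\lambda+\lambda')=0\]
Since $k(\lambda)=0$ if $L(\lambda)$ is one--dimensional, $k(\varpi)>0$ for some fundamental weight $\varpi$. By (b), $(\beta,\beta)\le(\varpi,\beta)\le(\rho,\beta)<2(\rho,\beta)$.
\end{pf}

\subsection{A subspace stable under the Stokes matrices}\label{ss:stable}
Fix henceforth $\lambda$ such that $k=k(\lambda)>0$ is maximal. Set $\V=H(L(\lambda))$, and
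\[\Sigma=\big(\Sigma(\lambda)\ten v_\lambda\big)\oplus\big(v_\lambda\ten\Sigma(\lambda)\big)\subset\V\ten\V\]
This is a $2k$--dimensional space of singular vectors of weight $2\lambda-\beta$. It is stable under $x^{(1)}$, and $\Omega^0$ acts on it by the scalar $m=(\lambda,\lambda-\beta)$.

\begin{lemma}
$\Sigma$ is stable under $\cR$ and $\cR_{21}$.
\end{lemma}
\begin{pf}
By symmetry, it suffices to consider $\cR$. Let $\psi\in\Sigma(\lambda)$. By Proposition \ref{ss:stokes}, $\cR(v_\lambda\ten\psi)=q^mv_\lambda\ten\psi$, and
\[\cR(\psi\ten v_\lambda)-q^m\psi\ten v_\lambda=\sum_{0<\eta\le\beta}w_\eta\qquad\text{where}\qquad w_\eta\in\V[\lambda-\beta+\eta]\ten\V[\lambda-\eta]\]
This vector is singular for $\Delta^{21}$. If it is non--zero, let $\eta$ be minimal with $w_\eta\ne0$. Apply $\Delta^{21}(E_i^{(r)})$, and take the component whose first factor has weight $\lambda-\beta+\eta$. This gives $(1\ten E_i^{(r)})w_\eta=0$ for all $i$ and $r\geq1$. By minimality of $\beta$, $\eta=\beta$. The sum therefore reduces to $w_\beta$, which lies in $v_\lambda\ten\Sigma(\lambda)$.
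\end{pf}

\subsection{Proof of Theorem \ref{ss:sing}}\label{ss:fuchs}
We compare the behaviour at $\infty$ and at $0$ of the solutions $Y_+\Sigma$. Let $\xi$ span $\bigwedge^{2k}\Sigma$, and let $a$ be the trace of $x^{(1)}$ on $\Sigma$. Set
\[g_\pm(z)=\big(\textstyle\bigwedge^{2k}G_\pm(z)\big)\xi=e^{-az}(\mp\iota z)^{-2khm}\big(\bigwedge^{2k}Y_\pm(z)\big)\xi\]
By Proposition \ref{ss:stokes} and Lemma \ref{ss:stable}, $g_+$ is a constant multiple of $g_-$ on each real half--axis. Both tend to $\xi$ at infinity, so the constants are $1$. Thus, $g_\pm$ glue to a holomorphic function $g$ on $\IC^\times$, which tends to $\xi$ at infinity. Since $0$ is a regular singularity,
\begin{equation}\label{eq:poly}
g\text{ is a polynomial in $z^{-1}$, with constant term }\xi\ne0
\end{equation}

If $h\in\IQ_{<0}$, choose a basis $\xi_1,\dots,\xi_{2k}$ of $\Sigma$ adapted to the filtration of \ref{ss:filt}, and let $c_j$ be the eigenvalue which labels the step of $\xi_j$. If $h\notin\IQ$, then $J\Sigma$ is stable under $J\cR_{21}\cR J^{-1}=q^{2\Omega}$, which separates the eigenvalues of $\Omega$. In that case, choose the basis so that $J\xi_j\in H(V^{c_j})$.

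In both cases, the $\xi_j$ with $c_j=c$ give linearly independent singular vectors of weight $2\lambda-\beta$ in $H(V^c)$. By minimality of $\beta$, the module $H(L(\nu))$, with $\nu\le2\lambda$, contains such a vector only if $\nu=2\lambda$ or $\nu=2\lambda-\beta$. By \ref{ss:km}, the corresponding eigenvalues are
\[m+(\lambda,\beta)\qquad\text{and}\qquad m-(\lambda,\beta)+b\]
The first eigenspace is $L(2\lambda)$, so it accounts for $k_0\le k(2\lambda)\le k$ of the $\xi_j$. By Lemma \ref{ss:bound}, the integer
\[N=\sum_j(c_j-m)=(2k-k_0)\,b-2(k-k_0)(\lambda,\beta)\]
is negative.

If $h\in\IQ_{<0}$, Lemma \ref{ss:res} (2) bounds $g(\iota s)$ by $s^{hN}$ times a power of $\log s$ as $s\to0^+$. Since $hN>0$, $g(\iota s)$ tends to $0$, contrary to \eqref{eq:poly}. If $h\notin\IQ$, Lemma \ref{ss:inf} shows that $g$ is $z^{hN}$ times an entire function. Since $hN\notin\IZ$, this also contradicts \eqref{eq:poly}.\qed

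\subsection{Proof of Theorem \ref{ss:B}}\label{ss:pfB}
Part (1) was proved in \ref{ss:div}. The inclusions $W_\IA(\lambda)\subseteq H(L(\lambda))_\IA\subseteq W^\vee_\IA(\lambda)$ specialise to maps
\begin{equation}\label{eq:sandwich}
W_q(\lambda)\longrightarrow H(L(\lambda))\longrightarrow W_q^\vee(\lambda)
\end{equation}
between modules with the same character. If $h\notin\IQ_{>0}$, the kernel of the second map has no singular vectors by Theorem \ref{ss:sing}, so the map is bijective.

If $h\notin\IQ_{<0}$, apply Theorem \ref{ss:sing} at $-h$. By Lemma \ref{ss:dual}, the images of the $F_i^{(r)}$, $r\geq1$, span all weight spaces of $H(L(\lambda))$ except the highest one. Hence $v_\lambda$ generates $H(L(\lambda))$, and the first map is bijective.\qed

\subsection{Proof of Theorem \ref{ss:C}}
Let $V=L(\lambda)$. The $a$th generator of $B_n$ acts on a solution of the KZ equations by continuing it so that $\arg(t_a-t_{a+1})$ increases by $\pi$, and then exchanging the two points and the two factors. For small $h$, it therefore multiplies the limit in Proposition \ref{ss:twist} by $(a\ a{+}1)q^{\Omega_{a,a+1}}$. By naturality of $\sJ_{n-1}$, the map $\xi\mapsto\sJ_n(t)\xi$ intertwines $(a\ a{+}1)R_{a,a+1}$ with this generator.

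Let $\mathsf{KZ}_\nu$ be the monodromy representation on $\Hom_\g(L(\nu),V^{\ten n})$. By \ref{ss:filt}, for any $h$ the module $H(V)^{\ten n}$ has a filtration which is stable under $U_q\g$ and $B_n$, with associated graded
\[\bigoplus_\nu H(L(\nu))\ten\mathsf{KZ}_\nu\]
If $h\notin\IQ_{>0}$, Theorem \ref{ss:sing} shows that the singular vectors of weight $\nu$ in $H(V)^{\ten n}\cong W_q^\vee(\lambda)^{\ten n}$ meet only one step of the filtration, and embed equivariantly in $v_\nu\ten\mathsf{KZ}_\nu$. They form the kernel of a holomorphic family of matrices, so their dimension is at least its generic value $\dim\mathsf{KZ}_\nu$. The embedding is therefore bijective.\qed

\section{The transfer theorem}\label{s:transfer}

In this section, we remove the apparent poles at integral $h$, and prove Theorem \ref{ss:A}.

\subsection{Integral values of $h$}\label{ss:int}

\begin{proposition}
$J_B$, $\gamma_\F$, $J_\F$, $\Upsilon_{\G\F}$ and $\Phi_B$ are regular and invertible at any $h_0\in\IZ$.
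\end{proposition}
\begin{pf}
Assume $h_0\ne0$. By Lemma \ref{ss:ss}, any lattice is the direct sum of its intersections with the isotypic components.

For simple $V_1,V_2$, the lattice $J_B(H_B(V_1)_\IA\ten H_B(V_2)_\IA)$ is therefore stable under the eigenprojections of $\Omega^B$. By Proposition \ref{ss:filt}, it is equal to $H_B(V_1\ten V_2)_\IA$. This is the claim for $J_B$.

Any maximal nested set comes from a chain of subdiagrams which grow by one vertex at a time. By \eqref{eq:gamma}, it suffices to treat $\gamma_\F$ when $|B\setminus B'|=1$. In that case $\Psi_\F(1)=1$. By \eqref{eq:gas}, $(\gamma_\F\psi)(1,ry')=Y_0(r)\psi(y')$, where $Y_0$ is the Frobenius solution of $\nabla_B$ on the line $r\mapsto(1,ry')$, and $C=\K_{B'}$. Thus, $\cL=\gamma_\F^{-1}H_B(V)_\IA$ is the module considered in \ref{ss:res}. It is a lattice for $U_q\fl_{B'}$, hence stable under the eigenprojections of $\K_{B'}$. By Lemma \ref{ss:res}, $\cL=H_{B'}(V)_\IA$.

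The remaining operators are expressed in terms of these by \eqref{eq:gamma}, \eqref{eq:twist} and \eqref{eq:rel}.
\end{pf}

\subsection{Proof of Theorem \ref{ss:A}}
(1) Let $h\notin\IQ$ or $h\in\IZ$. Define $\IO_\g^h$ by
\begin{itemize}
\item the braided monoidal categories $(\cO_B,\Phi_B,(1\,2)q^{\Omega^B})$
\item the restriction functors $F_\F=(\Res,J_\F)$
\item the De Concini--Procesi associators $\Upsilon_{\G\F}$
\item the local monodromies $S_i=q^{\varkappa+\K_{\alpha_i}}\wt s_i$.
\end{itemize}
These data, as well as $J_B$ and $\gamma_\F$, are regular and invertible at $h$ by Section \ref{s:cas} and Proposition \ref{ss:int}.

The composition \eqref{eq:sandwich} is bijective, by \ref{ss:pfB} if $h\notin\IQ$, and by Lemma \ref{ss:ss} (2) if $h\in\IZ$. Hence $\cO_{q,B}$ is semisimple. The functor $H_B$ preserves characters and induces a bijection on simple objects, so it is an equivalence. By \eqref{eq:twist} and Proposition \ref{ss:any}, $(H_B,J_B)$ is braided monoidal.

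The isomorphisms $\gamma_\F$ are $U_q\fl_{B'}$--linear by \ref{ss:any}, monoidal by \eqref{eq:rel}, and satisfy \eqref{eq:gamma}. Finally, $\gamma_{\{i\}}$ carries $S_i$ to $q^\varkappa T_i$, by Lemma \ref{ss:mon} and Proposition \ref{ss:any}. The data of $\IO_\g^h$ are therefore obtained from those of $\IO_q$ by transport along $(H_B,\gamma_\F)$. In particular, they satisfy the axioms of a braided Coxeter category with trivial vertical joins, and $(H_B,\gamma_\F)$ is an equivalence.

(2) Let $h\in\IQ\setminus\IZ$. Since $\gcd(d_i)=1$, some $q_i^2$ has finite order $\ell>1$. If $\lambda(\alpha_i^\vee)=\ell$, then $F_iv_\lambda$ is a non--zero singular vector in $W_q(\lambda)$. Thus $W_q(\lambda)$ is indecomposable but not simple, while $\cO_D$ is semisimple.\qed

\subsection{Extended Kac--Moody algebras}\label{ss:rem}
By Proposition \ref{ss:wave} (3), the operators $J_B$, $J_\F$, $\gamma_\F$, $\Phi_B$, $\sigma_i$, $E_i$ and $F_i$ only depend on the action of the derived subalgebra of $\fl_B$. Replacing $\fl_B$ by the subalgebra $\overline\g_B$ of an extended Kac--Moody algebra \cite[\S12]{ATL1} only changes $q^{\Omega^0}$ and $q^\varkappa$, by the same factors on the classical and quantum sides. Moreover, all constructions extend by naturality to arbitrary direct sums of simple modules, so that weight spaces may be infinite--dimensional. Theorem \ref{ss:A} therefore also holds for the integrable modules in the categories $\cO_{\infty,\overline\g_B}$, which is the setting of the main theorem of \cite{ATL1}.

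\end{document}
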